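\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\la{\langle}
\def\ra{\rangle}
\def\gh{{\mathfrak g}}
\def\bh{{\mathbf h}}
\def\bn{{\mathbf n}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Estimates on the critical Ising magnetization]
{\bf Sharp estimates on the distribution of the magnetization of the critical two-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the law of the total magnetization of the critical Ising model on the $L\times L$ torus. We prove two-sided estimates on its point probabilities which are global in the value of the magnetization, and we find their exact asymptotics outside the critical window. Every scaling limit is shown to have a density asymptotic to $(2^{1/4}+2^{-1/2})^{-1}\sqrt{120a/\pi}\,x^7e^{-ax^{16}}$, where $a$ is determined by the critical isotherm. This proves, in dimension two, a conjecture made by Bruce in 1995, including his formula for the constant.
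\end{abstract}

\maketitle

\section{Introduction and main results}

The magnetization of a critical Ising model is the basic example of a sum of dependent random variables with a non-Gaussian limit. Its law under periodic boundary conditions has been a standard tool for locating and classifying critical points since \cite{Bi}. No formula for this law is known, even in dimension two, and much attention has therefore gone to its tails. See \cite{BDR, Br, HBMJ, TB} for predictions and simulations, and \cite{CGN1, CGN2} for rigorous results. In this paper, we determine the tails in dimension two.

Fix $\beta=\frac12\log(1+\sqrt2)$, the critical value for $\Z^2$. For a finite graph $G=(V,E)$ and a field $h$, let
$$
Z_G(h):=2^{-|V|}\sum_{\sigma\in\{\pm1\}^V}\exp\Big(\beta\sum_{xy\in E}\sigma_x\sigma_y+h\sum_{x\in V}\sigma_x\Big).
$$
For real $h$, the corresponding expectation is denoted by $\la\cdot\ra_{G,h}$, and $h$ is omitted when it is zero. Let $\T_L=(\Z/L\Z)^2$ with $L\ge3$, and put $N=L^2$ and $Z_L=Z_{\T_L}$. The magnetization $M=\sum_x\sigma_x$ takes values in $\mathcal S_L=\{-N,-N+2,\dots,N\}$. We study
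$$
P_L(k):=\la {\bf 1}_{\{M=k\}}\ra_{\T_L},\qquad k\in\mathcal S_L .
$$
Define
$$
f(h):=\lim_{L\to\infty}\frac{\log Z_L(h)}{N},\qquad \phi(h):=f(h)-f(0),\qquad I(\mu):=\sup_{h\in\R}\big(h\mu-\phi(h)\big).
$$
Two known results supply the constants in our theorems.

\smallskip
\noindent{\bf (M)} (Camia, Jiang and Newman \cite{CJN2}.) The limit $B:=\lim_{h\downarrow0}h^{-1/15}\phi'(h)$ exists and belongs to $(0,\infty)$. Here $\phi'(h)$ is the infinite-volume magnetization.

\smallskip
\noindent{\bf (Z)} (Ferdinand and Fisher \cite{FF}; see also \cite{KSW}.) As $L\to\infty$,
$$
\kappa_L:=Z_L(0)e^{-Nf(0)}\longrightarrow\kappa:=2^{1/4}+2^{-1/2}.
$$

Let $\delta$ be the exponent of the critical isotherm, so that $\delta=15$ here. Bruce \cite{Br} conjectured that the limiting density of the rescaled magnetization on a torus satisfies
\begin{equation}\label{bruce}
p(x)\sim p_\infty\, x^{(\delta-1)/2}e^{-ax^{\delta+1}}\quad\text{as }x\to\infty,
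\qquad \frac12\log\frac{2\pi p_\infty^2}{a\delta(\delta+1)}=U_0,
\end{equation}
where $U_0=-\log\kappa$ is the universal finite-size amplitude of the free energy. The main objective of this paper is to prove \eqref{bruce} for the model above.

This form of the tail has been examined numerically in \cite{Br, HBMJ, TB}, with differing conclusions, and by renormalization group methods in \cite{BDR}. To our knowledge, the best rigorous result is that of Camia, Garban and Newman \cite{CGN2}. For the scaling limit $X$ of the magnetization in a square with plus, minus or free boundary conditions, they proved that $X$ has a smooth density and that $\log\P(X>x)\sim-cx^{16}$. This leaves a factor $e^{o(x^{16})}$ undetermined. On the lattice, precise local large deviations at a fixed non-zero field are classical (see \cite{DS}), but those results are not uniform as the field tends to zero at the critical temperature.

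By Lemma \ref{l:phi} below, $\phi'$ is an increasing bijection from $(0,\infty)$ onto $(0,1)$. For $k\in\mathcal S_L$ we abbreviate
\begin{equation}\label{param}
\mu:=\frac{|k|}{N},\qquad \xi:=\frac{|k|}{L^{15/8}},\qquad T:=N\mu^{16}(1-\mu)=\xi^{16}(1-\mu).
\end{equation}
Thus $T\to\infty$ exactly when $|k|/L^{15/8}\to\infty$ and $N-|k|\to\infty$. We now state our results.

\begin{thm}\label{t:main1}
There are constants $T_0,C\ge1$ such that for all $L\ge3$ and $k\in\mathcal S_L$ with $T\ge T_0$,
$$
P_L(k)=\frac{1+\eps_{L,k}}{\kappa_L}\,\sqrt{\frac{2}{\pi N\phi''(h)}}\;e^{-NI(\mu)},
\qquad |\eps_{L,k}|\le\frac{C}{\sqrt T},
$$
where $h=(\phi')^{-1}(\mu)$.
\end{thm}

\begin{thm}\label{t:main2}
For all $L\ge3$ and $k\in\mathcal S_L$ with $|k|<N$,
$$
P_L(k)\asymp L^{-15/8}\,\frac{(1+\xi)^7}{\sqrt{1-\mu}}\;e^{-NI(\mu)}.
$$
\end{thm}

Put $a:=1/(16B^{15})$. Let $q_*$ be the density of the spectrally negative stable law of index $16/15$ determined by
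\begin{equation}\label{stable}
\int_\R e^{zx}q_*(x)dx=\psi_*(z):=\exp\big(\tfrac{15}{16}Bz^{16/15}\big),\qquad \re z\ge0 .
\end{equation}

\begin{thm}\label{t:main3}
{\rm (1)} The laws of $M/L^{15/8}$ are tight. Every limit point as $L\to\infty$ has an even, strictly positive, real-analytic density $p$. Along the corresponding sequence,
$$
\sup_{k\in\mathcal S_L}\big|\tfrac12L^{15/8}P_L(k)-p(k/L^{15/8})\big|\to0 .
$$
{\rm (2)} There is a constant $c>0$ such that every such $p$ satisfies
\begin{equation}\label{e:stable}
p(x)=\kappa^{-1}q_*(x)\big(1+O(e^{-cx^8})\big)\qquad\text{as }x\to\infty .
\end{equation}
In particular, \eqref{bruce} holds:
\begin{equation}\label{e:bruce}
p(x)=\frac{\sqrt{120a/\pi}}{2^{1/4}+2^{-1/2}}\;x^7e^{-ax^{16}}\big(1+O(x^{-16})\big).
\end{equation}
\end{thm}

\begin{remark}
{\rm (1) The constants in Theorem \ref{t:main3}(2) do not depend on the limit point. We neither use nor prove that the limit point is unique.

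\noindent
(2) The conjecture \eqref{bruce} has also been made in dimension three. We prove nothing about that case.}
\end{remark}

Our method comes from the work of Cho and Kim \cite{CK} on transition densities of subordinators. In \cite[Proposition 3.2]{CK}, the Laplace transform is inverted along the vertical line through the saddle point. The resulting integral is shown to be Gaussian as soon as one scale-free parameter is large, wherever the saddle point lies. The remaining window is then treated by a convolution and a compactness argument \cite[Section 3.2]{CK}. We follow both steps. The volume $N$ plays the role of time, $\phi$ that of the Laplace exponent, and $\sqrt T$ that of the large parameter.

The magnetization has no L\'evy measure, so two substitutes are needed. The first is a bound on the tilted characteristic function (Lemma \ref{l:cf}). For this we adapt the decomposition into mesoscopic boxes used at zero field in \cite{CGN2}. The second replaces the exact exponential form of the Laplace transform. We show in Proposition \ref{p:fs} that $Z_L(h)e^{-Nf(h)}$, which is close to $\kappa$ at $h=0$, is close to $1$ once $h\gg L^{-15/8}$. It was Bruce's observation that this change should fix the constant $p_\infty$.

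Proposition \ref{p:fs} is a finite-volume relative of the exponential decay of correlations at rate $h^{8/15}$. That decay was proved in \cite{CJN1}, and again with random currents in \cite{KR}. From those papers we take the idea that a long path meets the ghost vertex with positive probability in each correlation length. We implement it by a short estimate on the free energy of a slit.

\smallskip
{\bf Notations}: The letters $c$ and $C$ stand for positive absolute constants which may vary between occurrences, and $F\asymp G$ means $cG\le F\le CG$. We write $s\wedge t=\min\{s,t\}$. On $\Z^2$, $|x|$ is the maximum norm, $\Lambda_n(x)=\{y:|y-x|\le n\}$, $\partial\Lambda_n(x)=\{y:|y-x|=n\}$ and $\Lambda_n=\Lambda_n(0)$. Sets of vertices are identified with induced subgraphs. We put $M_A=\sum_{x\in A}\sigma_x$ and $\sigma_A=\prod_{x\in A}\sigma_x$. In $\la\cdot\ra^\tau_{Q,h}$, the spins outside $Q$ are fixed according to $\tau\in\{\pm1\}^{\Z^2\setminus Q}$. Without a superscript, the boundary condition is free. For $h>0$ we always write $r:=h\wedge1$. Finitely many values of $L$ affect only the constants, so $L$ is assumed large in all proofs.

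\section{Correlation inequalities and basic estimates}

We use the following standard facts. In the first two, fields may depend on the site.

\smallskip
\noindent{\bf (G)} (Griffiths' inequalities; see \cite[Chapter 3]{FV}.) If all couplings and fields are non-negative, then $\la\sigma_A\ra$ is non-negative and is non-decreasing in each of them. For real fields $\bh$, one has $|\la\sigma_A\ra_{\bh}|\le\la\sigma_A\ra_{|\bh|}$.

\smallskip
\noindent{\bf (GHS)} (\cite{GHS}.) If all couplings and fields are non-negative, then the covariance of $\sigma_x$ and $\sigma_y$ is non-increasing in each field.

\smallskip
\noindent{\bf (LY)} (The Lee--Yang theorem; see \cite[Chapter 3]{FV}.) All complex zeros of $Z_L$ are purely imaginary.

\smallskip
\noindent{\bf (RSW)} (\cite[Sections 1 and 5]{DHN}, which uses \cite{Wu}.) Consider the critical FK-Ising measure on $\Lambda_{2n}$, $n\ge1$, with any boundary condition. With probability at least $c$, an open circuit in $\Lambda_{2n}\setminus\Lambda_n$ surrounds $\Lambda_n$. With probability at least $c$, no open path joins $\Lambda_n$ to $\partial\Lambda_{2n}$. The probability that an open path joins $0$ to $\partial\Lambda_n$ is $\asymp n^{-1/8}$.

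\smallskip
By the Edwards--Sokal coupling (see \cite{Gr}), {\bf (RSW)} gives
\begin{equation}\label{crit}
\la\sigma_0\ra^+_{\Lambda_n}\le Cn^{-1/8}\qquad\text{and}\qquad
\la\sigma_x\sigma_y\ra_{\Lambda_{8n}}\ge cn^{-1/4}\quad\text{for }x,y\in\Lambda_n .
\end{equation}
For the second bound, apply the FKG inequality to the circuit above and to open paths from $x$ to $\partial\Lambda_{3n}(x)$ and from $y$ to $\partial\Lambda_{3n}(y)$.

\begin{lemma}\label{l:box}
Let $n\ge1$, $Q=\Lambda_n$, $s=n^{-15/8}$ and $0\le h\le s$. The following hold for every $\tau$.

\noindent{\rm (1)} $\la e^{2s|M_A|}\ra^\tau_{Q,h}\le C$ for all $A\subset Q$.

\noindent{\rm (2)} There is an absolute constant $v_0\in(0,1)$ such that $|\la e^{ivsM_Q}\ra^\tau_{Q,h}|\le e^{-cv^2}$ for $|v|\le v_0$.
\end{lemma}
\begin{proof}
(1) Let $x,y\in Q$ with $|x-y|\ge2$. Fix to $+1$ all spins outside two non-adjacent boxes in $Q$ centered at $x$ and $y$, with radii $\lfloor|x-y|/2-1\rfloor\wedge(n-|x|)$ and $\lfloor|x-y|/2-1\rfloor\wedge(n-|y|)$. Then {\bf (G)} and \eqref{crit} give
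$$
\la\sigma_x\sigma_y\ra^+_Q\le C\big((1+|x-y|)^{-1/4}+(1+n-|x|)^{-1/4}+(1+n-|y|)^{-1/4}\big).
$$
This bound is trivial for $|x-y|<2$. Summing it, we get $\la M_Q^2\ra_Q^+\le Cn^{15/4}=Cs^{-2}$. Next, expand the exponentials in monomials and use {\bf (G)}, and then use {\bf (GHS)}. This yields
$$
\la e^{\pm2sM_A}\ra^\tau_{Q,h}\le\la e^{2sM_Q}\ra^+_{Q,s}\le\la e^{3sM_Q}\ra^+_Q
\le\exp\big(3s\la M_Q\ra_Q^++\tfrac92s^2\la M_Q^2\ra_Q^+\big)\le C.
$$

(2) Put $X=sM_Q$. We claim that $\Var X\ge c$. By compactness we may assume that $n\ge16$.

First let $h=0$. In the Edwards--Sokal coupling for $\la\cdot\ra^\tau_Q$, the edges follow the wired FK measure, conditioned on the decreasing event that no two outer vertices with opposite values of $\tau$ are connected. Let $\mathcal C$ be the set of vertices of $Q$ connected to the outside. By {\bf (RSW)} and the FKG inequality, $\mathcal C$ misses $\Lambda_{\lfloor n/2\rfloor}$ with probability at least $c$. Given $\mathcal C$ and its spins, the spins on $Q\setminus\mathcal C$ form an Ising model with free boundary condition. On the event just described, {\bf (G)} and \eqref{crit} show that the conditional variance of $M_Q$ is at least
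$$
\sum_{x,y\in\Lambda_m}\la\sigma_x\sigma_y\ra_{\Lambda_{8m}}\ge cn^{15/4},\qquad m=\lfloor n/16\rfloor .
$$
This proves the claim for $h=0$.

For general $h$, put $t=h/s\in[0,1]$, and let $X_1,X_2$ be independent copies of $X$ at zero field. The variance of $X$ at field $h$ equals
$$
\frac{\E[(X_1-X_2)^2e^{t(X_1+X_2)}]}{2(\E e^{tX_1})^2}
\ge\frac{(\E(X_1-X_2)^2)^2}{2(\E e^{tX_1})^2\,\E[(X_1-X_2)^2e^{-t(X_1+X_2)}]}\ge c,
$$
by the Cauchy--Schwarz inequality and (1). The claim follows.

The fourth moment of $X$ is bounded by (1). Hence $|\la e^{ivX}\ra^\tau_{Q,h}|^2\le1-v^2\Var X+Cv^4$, which gives the result.
\end{proof}

\begin{lemma}\label{l:cf}
Let $\Gamma\subset\T_L$ contain a square with $\lfloor L/3\rfloor$ vertices on each side. Let $\E$ denote $\la\cdot\ra_{\T_L,h}$ conditioned on arbitrary values of the spins outside $\Gamma$. Then, for $|u|\le\pi/2$,
\begin{align}
|\E e^{iuM_\Gamma}|&\le\exp\big(-cNe^{-2h}u^2\big)&&\text{if }h\ge0,\label{cf1}\\
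|\E e^{iuM_\Gamma}|&\le\exp\big(-cNu^2(h+|u|+L^{-15/8})^{-14/15}\big)&&\text{if }0\le h\le1.\label{cf2}
\end{align}
\end{lemma}
\begin{proof}
Choose at least $cN$ pairwise non-adjacent vertices of $\Gamma$, and condition on all other spins. The chosen spins become independent. Each equals $+1$ with a probability $\rho$ satisfying $\rho(1-\rho)\ge ce^{-2h}$, and the squared modulus of its characteristic function is $1-4\rho(1-\rho)\sin^2u$. This proves \eqref{cf1}.

Put $b=h+|u|+L^{-15/8}$ and $n=\lfloor\eps b^{-8/15}\rfloor$, where $\eps=v_0/100$. If $n=0$, then $b\ge c$ and \eqref{cf2} follows from \eqref{cf1}. Otherwise $1\le n\le L/100$, and $\Gamma$ contains at least $cN/n^2$ disjoint and pairwise non-adjacent translates of $\Lambda_n$. Condition on all spins outside them. Since $(h+|u|)n^{15/8}\le v_0$, Lemma \ref{l:box}(2) applies to each translate. We obtain the bound
$$
\exp\big(-cu^2n^{15/4}\cdot N/n^2\big)=\exp\big(-cNu^2n^{7/4}\big).
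$$
As $n^{7/4}\asymp b^{-14/15}$, this is \eqref{cf2}.
\end{proof}

Put $c_*=2\beta-\log2$. By {\bf (LY)}, there are numbers $\zeta_j$ of modulus one such that $Z_L(z)=e^{Nf_L(z)}$ for $\re z>0$, where
\begin{equation}\label{LY}
f_L(z)=c_*+z+\frac1N\sum_{j=1}^N\log(1-\zeta_je^{-2z}),\qquad
f_L'(z)=\frac1N\sum_{j=1}^N\frac{1+\zeta_je^{-2z}}{1-\zeta_je^{-2z}} .
\end{equation}
By Vitali's theorem, $f$ and $\phi$ extend analytically to $\{\re z>0\}$, and $f_L\to f$ locally uniformly there. The function $f_L'$ has positive real part and is real on $(0,\infty)$. Hence Carath\'eodory's inequality in the disc $\{|z-h|<h\}$ gives
\begin{equation}\label{cara}
|f_L'(z)|\le7f_L'(h)\quad\text{and}\quad|\phi'(z)|\le7\phi'(h)\qquad\text{for }|z-h|\le3h/4 .
\end{equation}
We also see from \eqref{LY} that
\begin{equation}\label{largeh}
|f_L(h)-c_*-h|+|f(h)-c_*-h|\le Ce^{-2h}\qquad\text{for }h\ge1 .
\end{equation}

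\begin{lemma}\label{l:phi}
For all $h>0$,
$$
\phi'(h)\asymp r^{1/15},\qquad 1-\phi'(h)\asymp e^{-2h},\qquad\phi''(h)\asymp r^{-14/15}e^{-2h}.
$$
Moreover, $|\phi'''(z)|\le C\phi''(h)/r$ for $|z-h|\le r/2$.
\end{lemma}
\begin{proof}
The variance of $M$ under $\la\cdot\ra_{\T_L,h}$ is $Nf_L''(h)$. Take $\Gamma=\T_L$ in Lemma \ref{l:cf}, and let first $u\to0$ and then $L\to\infty$. This gives the lower bound on $\phi''$.

Consider the disc $|z-h|\le3r/4$. If $h\le1$, then $|\phi'(z)|\le Ch^{1/15}$ on it by \eqref{cara} and {\bf (M)}. If $h\ge1$, then $|\phi'(z)-1|\le Ce^{-2h}$ on it by \eqref{LY}. Cauchy's estimates now give the upper bounds on $\phi''$ and $\phi'''$. Since $\phi'(0+)=0$ and $\phi'(\infty)=1$, the first two comparisons follow by integration.
\end{proof}

\section{Proofs of the lattice results}

\subsection{Estimates on the finite-size correction}
In this subsection, we bound
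$$
D_L(z):=N\big(f_L(z)-f(z)\big),\qquad\re z>0.
$$
For a nearest-neighbor path $\gamma$ in $\Lambda_R$ from $0$ to $\partial\Lambda_R$, viewed as a set of vertices, define
$$
W_\gamma(h):=\frac{\la\exp(hM_{\Lambda_R\setminus\gamma})\ra_{\Lambda_R\setminus\gamma}}{\la\exp(hM_{\Lambda_R})\ra_{\Lambda_R}}
\qquad\text{and}\qquad W_R^*(h):=\max_\gamma W_\gamma(h).
$$

\begin{lemma}\label{l:current}
If $R\ge1$, $L\ge2R+2$ and $h>0$, then
$$
0\le f_L'(h)-\la\sigma_0\ra_{\Lambda_R,h}\le f_L'(h)\,W^*_R(h).
$$
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda_R\subset\T_L$, and note that $f_L'(h)=\la\sigma_0\ra_{\T_L,h}$.

We recall the random current representation. Add to a graph $G$ a ghost vertex $\gh$ joined to every vertex. Put $J_e=h$ on the new edges and $J_e=\beta$ on the old ones. A current $\bn$ assigns non-negative integers to the edges and has weight $\prod_eJ_e^{\bn_e}/\bn_e!$. Its sources are the vertices at which the sum of the incident values is odd, and connections refer to edges with positive value. The sourceless currents have total weight $Z_G(h)$. Those with source set $\{0,\gh\}$ have total weight $Z_G(h)\la\sigma_0\ra_{G,h}$.

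Let $\bn_1$ be a current for $\T_L$ with source set $\{0,\gh\}$, and let $\bn_2$ be an independent sourceless current for $\Lambda$. Each is sampled in proportion to its weight. The switching lemma for nested graphs \cite[Lemma 2.2]{ADS} gives
$$
\frac{\la\sigma_0\ra_{\Lambda,h}}{\la\sigma_0\ra_{\T_L,h}}
=\P\big(\bn_1+\bn_2\text{ connects }0\text{ to }\gh\text{ within }\Lambda\cup\{\gh\}\big).
$$
The current $\bn_1$ contains a self-avoiding path from $0$ to $\gh$. Choose one as a function of $\bn_1$. If the event above fails, this path visits $\partial\Lambda_R$, and its initial part $\gamma$ up to the first such visit is not connected to $\gh$ by $\bn_2$. By independence, it suffices to prove that for each fixed $\gamma$,
\begin{equation}\label{noghost}
\P(\bn_2\text{ does not connect }\gamma\text{ to }\gh)\le W_\gamma(h).
\end{equation}

For $\gamma\subset S\subset\Lambda$, let $w(S)$ be the total weight of the sourceless currents on the lattice edges inside $S$ which connect every vertex of $S$ to $\gamma$. It does not depend on $h$. Decomposing according to the set of vertices connected to $\gamma$, we see that the left side of \eqref{noghost} equals $\sum_Sw(S)Z_{\Lambda\setminus S}(h)/Z_\Lambda(h)$. The same decomposition at zero field gives $\sum_Sw(S)Z_{\Lambda\setminus S}(0)=Z_\Lambda(0)$. Finally, by {\bf (G)},
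$$
\frac{Z_{\Lambda\setminus S}(h)}{Z_{\Lambda\setminus S}(0)}=\la\exp(hM_{\Lambda\setminus S})\ra_{\Lambda\setminus S}\le\la\exp(hM_{\Lambda\setminus\gamma})\ra_{\Lambda\setminus\gamma}.
$$
These three facts imply \eqref{noghost}.
\end{proof}

\begin{lemma}\label{l:slit}
We have $W^*_R(h)\le(\cosh h)^{-R}$ for all $h>0$, and
$$
W^*_R(h)\le C\exp(-cRh^{8/15})\qquad\text{for all }0<h\le1 .
$$
\end{lemma}
\begin{proof}
Fix $\gamma$. By {\bf (G)}, deleting the edges incident to $\gamma$ decreases the denominator of $W_\gamma(h)$. After this deletion, the denominator is $(\cosh h)^{|\gamma|}$ times the numerator. This proves the first bound.

Now let $h\le1$. For a site-dependent field $\bh\ge0$, write $\la\cdot\ra_\bh$ for the expectation on $\Lambda_R$ and $\la\cdot\ra'_\bh$ for the one on $\Lambda_R\setminus\gamma$. In the latter we set $\sigma_x=0$ for $x\in\gamma$. By {\bf (G)},
\begin{equation}\label{mono}
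\la\sigma_{x_1}\cdots\sigma_{x_m}\ra'_\bh\le\la\sigma_{x_1}\cdots\sigma_{x_m}\ra_\bh\qquad\text{for all }x_1,\dots,x_m\in\Lambda_R .
\end{equation}
Put $W(\bh)=\la e^{\bh\cdot\sigma}\ra'_0/\la e^{\bh\cdot\sigma}\ra_0$. Since $\partial\log W/\partial\bh_x=\la\sigma_x\ra'_\bh-\la\sigma_x\ra_\bh\le0$, the function $W$ is non-increasing in each coordinate. We may therefore keep the field only in some well-chosen boxes.

Let $n=\lfloor h^{-8/15}\rfloor$, so that $1/4\le hn^{15/8}\le1$. Let $\ell=Kn$, where the integer $K\ge8$ will be fixed below, and let $J=\lfloor R/(20\ell)\rfloor$. For $0\le j<J$, choose $z_j\in\gamma$ with $|z_j|=20\ell j$. The boxes $\Lambda_{6\ell}(z_j)$ are disjoint and contained in $\Lambda_R$.

\smallskip
\noindent{\it Step 1.} We find a small box near $z_j$ which is cut evenly by $\gamma$. Follow $\gamma$ from $z_j$ until it first reaches $\partial\Lambda_{2\ell}(z_j)$. Choose lattice coordinates in which $z_j=0$ and the point reached has first coordinate $2\ell$. Then $\gamma$ contains a path $\gamma_j$ crossing $[0,2\ell]\times[-2\ell,2\ell]$ from left to right. Let
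$$
\mathcal R=[0,2\ell]\times[-5\ell,5\ell],
$$
and let $U$ be the component of $\mathcal R\setminus\gamma_j$ containing the top side of $\mathcal R$. The set $U$ contains all points of $\mathcal R$ above height $2\ell$. By planarity, it contains none below height $-2\ell$.

Slide the box $\Lambda_n((\ell,m))$ from $m=-3\ell$ to $m=3\ell$. The proportion of its points lying in $U$ goes from $0$ to $1$, and changes by at most $1/(2n+1)\le1/3$ at each step. Hence this proportion belongs to $[1/3,2/3]$ for one of these boxes, which we call $Q_j$.

\smallskip
\noindent{\it Step 2.} Let $x\in Q_j\cap U$ and $y\in Q_j\setminus U$, and let $\bh\ge0$ vanish on $\Lambda_{6\ell}(z_j)$. We claim that $\la\sigma_x\sigma_y\ra'_\bh\le C\ell^{-1/4}$, with $C$ independent of $K$.

This is trivial if $x$ or $y$ lies on $\gamma$. Otherwise, restore the vertices of $\gamma\setminus\gamma_j$ and fix all spins outside $\mathcal R$ to $+1$. By {\bf (G)}, this increases the expectation. The two spins are now independent, because $x$ and $y$ lie in different components of $\mathcal R\setminus\gamma_j$. Since $\Lambda_{\ell-n}(x)$ and $\Lambda_{\ell-n}(y)$ are contained in $\mathcal R$, each spin has mean at most $\la\sigma_0\ra^+_{\Lambda_{\ell-n}}\le C\ell^{-1/8}$. The claim follows.

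On the other hand, the box of radius $8n$ concentric with $Q_j$ is contained in $\mathcal R$. Thus $\la\sigma_x\sigma_y\ra_\bh\ge cn^{-1/4}$ by {\bf (G)} and \eqref{crit}. We can therefore fix an absolute constant $K$ such that
\begin{equation}\label{gap}
\la\sigma_x\sigma_y\ra_\bh-\la\sigma_x\sigma_y\ra'_\bh\ge cn^{-1/4}.
\end{equation}
By Step 1, there are at least $cn^4$ such pairs $(x,y)$.

\smallskip
\noindent{\it Step 3.} Let $\bh^j$ equal $h$ on $Q_0\cup\dots\cup Q_{j-1}$ and $0$ elsewhere. Then $W(\bh^0)=1$ and
$$
\frac{W(\bh^{j+1})}{W(\bh^j)}=\frac{\la\exp(hM_{Q_j})\ra'_{\bh^j}}{\la\exp(hM_{Q_j})\ra_{\bh^j}} .
$$
Expand both exponentials. Apply \eqref{gap} to the quadratic terms which it covers and \eqref{mono} to all other terms. We find that the denominator exceeds the numerator by at least $ch^2n^{15/4}\ge c/16$. By Lemma \ref{l:box}(1), applied conditionally on the spins outside $Q_j$, the denominator is at most $C$. Hence the ratio is at most $1-c$, and
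$$
W_\gamma(h)\le W(\bh^J)\le(1-c)^J\le C\exp(-cRh^{8/15}).\qedhere
$$
\end{proof}

\begin{prop}\label{p:fs}
For all $h\ge4L^{-15/8}$ and all complex $z$ with $|z-h|\le r/2$,
$$
|D_L(z)|\le C\exp(-cLr^{8/15}).
$$
\end{prop}
\begin{proof}
We first observe that
\begin{equation}\label{mL}
f_L'(s)\le C(s\wedge1)^{1/15}\qquad\text{for }s\ge L^{-15/8}.
\end{equation}
Indeed, put $n=\lfloor s^{-8/15}/4\rfloor\le L/4$. If $n=0$, use $f_L'\le1$. Otherwise Lemma \ref{l:box}(1) gives $f_L'(s)=\la M_{\Lambda_n}\ra_{\T_L,s}/|\Lambda_n|\le Cn^{-1/8}$.

Let $R=\lfloor L/2\rfloor-1$. Apply Lemma \ref{l:current} with this $R$ to both $\T_L$ and $\T_{L'}$, and let $L'\to\infty$. We get
$$
|f_L'(s)-f'(s)|\le C(s\wedge1)^{1/15}\,W_R^*(s)\qquad\text{for }s\ge L^{-15/8}.
$$
By \eqref{largeh}, $D_L(s)\to0$ as $s\to\infty$. Put $\lambda=Lr^{8/15}$. For real $h\ge L^{-15/8}$, Lemma \ref{l:slit} and the substitution $v=Ls^{8/15}$ yield
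\begin{align}\label{real}
|D_L(h)|&\le CN\int_r^1s^{1/15}e^{-cLs^{8/15}}ds+CN\int_1^\infty(\cosh s)^{-R}ds\nonumber\\
&\le C\int_\lambda^\infty ve^{-cv}dv+Ce^{-cL}\le Ce^{-c\lambda}.
\end{align}

Now let $h\ge4L^{-15/8}$ and consider the disc $|z-h|\le3r/4$. On its real diameter, $|D_L|\le Ce^{-c\lambda}$ by \eqref{real}. On the whole disc, $|D_L'|\le CNr^{1/15}$ by \eqref{cara} and \eqref{mL}, and so $|D_L|\le CNr^{16/15}=C\lambda^2$. In each half-disc, the harmonic measure of the diameter is bounded below by an absolute constant at points with $|z-h|\le r/2$. The two-constants theorem now gives the result.
\end{proof}

\subsection{Estimates outside the critical window}
Here we carry out the inversion through the saddle point, following \cite[Section 3.1]{CK}.

\begin{proof}[Proof of Theorem \ref{t:main1}]
By symmetry we assume that $k>0$. Then $k=N\phi'(h)$ and $I(\mu)=h\phi'(h)-\phi(h)$. Put $V=N\phi''(h)$. By Lemma \ref{l:phi},
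\begin{equation}\label{VT}
V\asymp N\mu^{-14}(1-\mu),\qquad Vr^2\asymp Nr^{16/15}e^{-2h}\asymp T,\qquad Lr^{8/15}\ge c\sqrt T .
\end{equation}
Thus, if $T_0\ge8$ is large enough, then $h\ge4L^{-15/8}$ and Proposition \ref{p:fs} applies.

Since $M-k$ is always even,
\begin{equation}\label{inv}
P_L(k)=\frac1\pi\int_{-\pi/2}^{\pi/2}\frac{Z_L(h+iu)}{Z_L(0)}e^{-(h+iu)k}du
=\frac{e^{-NI(\mu)}}{\pi\kappa_L}\int_{-\pi/2}^{\pi/2}F(u)du,
\end{equation}
where
$$
F(u)=\exp\Big(N\big(\phi(h+iu)-\phi(h)-iu\phi'(h)\big)+D_L(h+iu)\Big).
$$
Write $u=rw$. If $|w|\le T^{-1/3}$, then Taylor's theorem, Lemma \ref{l:phi}, Proposition \ref{p:fs} and \eqref{VT} give
$$
F(u)=e^{-Vu^2/2}\Big(1+O\big(T|w|^3+e^{-c\sqrt T}\big)\Big).
$$
Since $Vu^2\asymp Tw^2$, this range contributes $\sqrt{2\pi/V}\,(1+O(T^{-1/2}))$ to the last integral in \eqref{inv}.

For the remaining range, note that $|F(u)|=e^{D_L(h)}|\la e^{iuM}\ra_{\T_L,h}|$. We use \eqref{cf2} when $h\le1$ and \eqref{cf1} when $h>1$. In both cases, by \eqref{VT},
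$$
|F(u)|\le C\exp\big(-cT(w^2\wedge|w|)\big)\qquad\text{for }|u|\le\pi/2 .
$$
Hence the range $|w|>T^{-1/3}$ contributes at most
$$
Cre^{-cT^{1/3}}\le CV^{-1/2}T^{1/2}e^{-cT^{1/3}}\le CV^{-1/2}T^{-1/2}.
$$
Substituting the two contributions into \eqref{inv} finishes the proof.
\end{proof}

\subsection{Estimates inside the critical window}
For bounded $\xi$ the Gaussian approximation is not available. We split the torus in two and use compactness instead.

\begin{lemma}\label{l:llt}
Along a sequence $L\to\infty$, let $Y_L$ be random variables with values in $e_L+2\Z$, where $e_L\in\Z$. Suppose that their characteristic functions satisfy the bound \eqref{cf2} with $h=0$, and that $Y_L/L^{15/8}$ converges in law. Then the limit has a real-analytic density $q$, and
$$
\sup_{l\in e_L+2\Z}\big|\tfrac12L^{15/8}\P(Y_L=l)-q(l/L^{15/8})\big|\to0 .
$$
\end{lemma}
\begin{proof}
Let $\chi_L$ be the characteristic function of $Y_L/L^{15/8}$, multiplied by the indicator of $\{|y|\le\pi L^{15/8}/2\}$. Then
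$$
\tfrac12L^{15/8}\P(Y_L=l)=\frac1{2\pi}\int_\R\chi_L(y)e^{-iyl/L^{15/8}}dy,
\qquad|\chi_L(y)|\le e^{-cy^2(1+|y|)^{-14/15}}.
$$
By dominated convergence, $\chi_L$ converges in $L^1$ to the characteristic function of the limit. That function decays faster than any exponential. Both assertions follow by Fourier inversion.
\end{proof}

\begin{prop}\label{p:window}
For every $\xi_0>0$, we have $P_L(k)\asymp L^{-15/8}$ for all $k\in\mathcal S_L$ with $|k|\le\xi_0L^{15/8}$, with constants depending only on $\xi_0$.
\end{prop}
\begin{proof}
The upper bound follows by integrating \eqref{cf2} with $h=0$.

Removing the rows at heights $0$ and $\lfloor L/2\rfloor$ leaves two cylinders $\Gamma_1$ and $\Gamma_2$. Let $\tau$ denote the spins on these rows. We prove the lower bound for $\P(M=k\mid\tau)$, uniformly in $\tau$. If it fails, there are sequences $L\to\infty$, $\tau_L$ and $k_L$ such that $k_L/L^{15/8}\to x\in\R$ and
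\begin{equation}\label{contra}
L^{15/8}\,\P(M=k_L\mid\tau_L)\to0 .
\end{equation}

Given $\tau_L$, the variables $M_{\Gamma_1}$ and $M_{\Gamma_2}$ are independent, and their sum differs from $M$ by a constant of modulus at most $2L$. Each $\Gamma_i$ can be partitioned into a bounded number of sets, each lying in a translate of $\Lambda_{\lfloor L/10\rfloor}$ contained in $\Gamma_i$. Hence the conditional laws of $M_{\Gamma_i}/L^{15/8}$ are tight by Lemma \ref{l:box}(1). Pass to a subsequence along which both converge. By Lemma \ref{l:cf}, Lemma \ref{l:llt} applies and provides real-analytic limiting densities $q_1$ and $q_2$. Summing over the values of $M_{\Gamma_1}$ in $[0,L^{15/8}]$, we obtain
$$
\liminf\tfrac12L^{15/8}\,\P(M=k_L\mid\tau_L)\ge\int_0^1q_1(y)q_2(x-y)dy .
$$
The integral is positive, because $q_1$ and $q_2$ are non-negative and have isolated zeros. This contradicts \eqref{contra}.
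\end{proof}

\subsection{Proof of Theorem \ref{t:main2}}
We may assume that $k\ge0$. Note that $\kappa_L\asymp1$ by {\bf (Z)}.

\smallskip
\noindent(i) Suppose that $T\ge T_0$. Then $\xi\ge1$, and $V^{-1/2}\asymp L^{-15/8}\xi^7(1-\mu)^{-1/2}$ by \eqref{VT}. The result follows from Theorem \ref{t:main1}.

\smallskip
\noindent(ii) Suppose that $T<T_0$ and $\mu\le1/2$. Then $\xi^{16}\le2T_0$, and $0\le NI(\mu)\le CN\mu^{16}\le C$ by Lemma \ref{l:phi}. The result follows from Proposition \ref{p:window}.

\smallskip
\noindent(iii) Suppose that $T<T_0$ and $\mu>1/2$. Then the number $j=(N-k)/2$ of minus spins satisfies $1\le j\le2^{15}T_0$. Each of the $\binom Nj$ configurations with $M=k$ has weight comparable to that of the all-plus configuration. Hence $P_L(k)\asymp N^je^{N(c_*-f(0))}$. For $h=(\phi')^{-1}(\mu)$, Lemma \ref{l:phi} gives $e^{2h}\asymp N$. Thus, by \eqref{largeh},
$$
e^{-NI(\mu)}=e^{N(f(h)-f(0))-h(N-2j)}\asymp N^je^{N(c_*-f(0))}.
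$$
Since $L^{-15/8}(1+\xi)^7(1-\mu)^{-1/2}\asymp1$ in this case, the proof is complete. \qed

\section{Relationship between the magnetization and a stable law}

In this last section, we let $L\to\infty$ in the estimates above and compare the resulting Laplace transform with \eqref{stable}.

\begin{proof}[Proof of Theorem \ref{t:main3}]
(1) For $\re z>0$,
\begin{equation}\label{mgfL}
\la\exp(zM/L^{15/8})\ra_{\T_L}=\kappa_L^{-1}\exp\big(N\phi(zL^{-15/8})+D_L(zL^{-15/8})\big).
\end{equation}
By {\bf (M)}, $N\phi(zL^{-15/8})\to\frac{15}{16}Bz^{16/15}$ for real $z>0$. By \eqref{cara} and Vitali's theorem, this convergence also holds in each disc $|z-t|<3t/4$ with $t>0$.

By {\bf (Z)} and Proposition \ref{p:fs}, the quantity \eqref{mgfL} is therefore bounded in $L$ for each real $z\ge4$. As $M$ is symmetric, the laws are tight. Moreover, along any sequence for which they converge, the moment generating functions converge on $\mathbb C$ to that of the limit, which we call $\psi$. The other assertions of (1) follow from Lemmas \ref{l:cf} and \ref{l:llt} and Proposition \ref{p:window}.

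\smallskip
(2) Let $t\ge4$. Passing to the limit in \eqref{mgfL} and using Proposition \ref{p:fs}, we get
\begin{equation}\label{near}
\psi(t+iy)=\kappa^{-1}\psi_*(t+iy)\big(1+O(e^{-ct^{8/15}})\big)\qquad\text{for }|y|\le t/2 .
\end{equation}
Passing to the limit in \eqref{cf2} with $h=tL^{-15/8}$, and using \eqref{near} at $y=0$, we get
\begin{equation}\label{far}
|\psi(t+iy)|\le C\psi_*(t)e^{-c|y|^{16/15}}\qquad\text{for }|y|\ge t/2 .
\end{equation}
The function $\psi_*$ also satisfies \eqref{far}. Indeed, $w\mapsto\re(1+iw)^{16/15}$ has derivative $-\frac{16}{15}\im(1+iw)^{1/15}<0$ on $(0,\infty)$. At infinity it is asymptotic to $\cos(8\pi/15)\,w^{16/15}$, and $\cos(8\pi/15)<0$.

For large $x$, choose the saddle point $t=(x/B)^{15}=16ax^{15}$. Then
$$
\tfrac{15}{16}Bt^{16/15}=15ax^{16},\qquad\psi_*(t)e^{-tx}=e^{-ax^{16}},\qquad t^{8/15}=(x/B)^8 .
$$
By Fourier inversion,
$$
p(x)=\frac1{2\pi}\int_\R\psi(t+iy)e^{-(t+iy)x}dy,
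$$
and the same formula relates $q_*$ to $\psi_*$. Subtract the two formulas, and use \eqref{near}, \eqref{far} and the bound $|\psi_*(t+iy)|\le\psi_*(t)$. This gives
\begin{equation}\label{diff}
|p(x)-\kappa^{-1}q_*(x)|\le Ce^{-ax^{16}}\big(te^{-ct^{8/15}}+e^{-ct^{16/15}}\big)\le Ce^{-ax^{16}-cx^8}.
\end{equation}

It remains to evaluate $q_*$. With $y=tw$,
$$
q_*(x)=\frac{16ax^{15}}{2\pi}e^{-ax^{16}}\int_\R\exp\Big(15ax^{16}\big((1+iw)^{16/15}-1-\tfrac{16}{15}iw\big)\Big)dw .
$$
The inner bracket equals $-\frac{8}{225}w^2+O(|w|^3)$ near $0$. We saw above that its real part is negative for $w\ne0$ and is at most $-c|w|^{16/15}$ for $|w|\ge1/2$. By Laplace's method, the integral equals $\big(15\pi/(8ax^{16})\big)^{1/2}(1+O(x^{-16}))$. Thus we recover the classical formula
$$
q_*(x)=\sqrt{120a/\pi}\;x^7e^{-ax^{16}}\big(1+O(x^{-16})\big).
$$
Together with \eqref{diff}, this proves \eqref{e:stable} and \eqref{e:bruce}. Finally, for $\delta=15$ and $p_\infty=\kappa^{-1}\sqrt{120a/\pi}$ we have $2\pi p_\infty^2/(a\delta(\delta+1))=\kappa^{-2}$, which is the second relation in \eqref{bruce}.
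\end{proof}

\end{document}
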